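# The surface electron gas: high-density asymptotics of the many-body Coulomb problem in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum particles with Coulomb repulsion, placed in a smooth container in $\mathbb R^3$, form a thin layer along the wall at high density. We prove that the $N$-body ground state energy is the capacitor energy plus the surface integral of a universal local energy. The error estimate has a power rate and is uniform in the coupling constant and in the number of spin states, so it covers strongly correlated layers. When correlations are weak, we derive the self-consistent subband model from the $N$-body problem, for both the energy and the electric field. We also determine the high-density limit of the three-dimensional Schrödinger–Poisson system with Fermi–Dirac or Boltzmann statistics. At infinite coupling we obtain the second term in Thomson's problem.

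## 1. Introduction and results

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain with connected complement, and let $G(x)=1/(4\pi|x|)$. The equilibrium density $\sigma$ is the probability density on $\partial\Omega$ with $G*\sigma=1/\mathrm{Cap}(\Omega)$ on $\overline\Omega$. It is smooth and strictly positive. Let $E_\Omega(N,g,q)$ be the ground state energy of
$$H=\sum_{i=1}^N-\Delta_i+g\sum_{i<j}G(x_i-x_j)\quad\text{on }\ \bigwedge^N L^2(\Omega;\mathbb C^q),$$
with Dirichlet conditions and $g>0$. Electrons have $q=2$. We allow $q=\infty$, with spin space $\ell^2$; this gives the bosonic ground state energy.

### 1.1 Previous results

El Hajj and Ben Abdallah [1] sought to explain the strong confinement of a two-dimensional electron gas by self-consistent electrostatics. For the one-dimensional Schrödinger–Poisson system with Boltzmann statistics, they proved exponentially accurate convergence to a half-line profile. They left open Fermi–Dirac statistics, Dirichlet conditions for the potential, and the multidimensional problem with its dependence on geometry.

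The other results I know fall into three groups.

* **Mean-field layers.** Dimension reduction is known when the confinement is imposed [2]. Flat sheets are treated in [3, 4].
* **Many-body bulk systems.** The thermodynamic limit of jellium [5], the local density approximation [6], and the equality of quantum jellium and the uniform electron gas [7] all concern matter that fills a volume.
* **Classical charges.** Kuijlaars and Saff [8] conjectured the $N^{3/2}$ term in Thomson's problem on the sphere. Its order is known; see [9]. Next-order limits were proved for Riesz gases in flat space [10] and for the logarithmic energy on the sphere [11]. Optimality of the triangular lattice in the plane was recently announced in [12, 13]. The latter still lists the spherical Coulomb asymptotics as a conjecture.

To my knowledge, no second-order asymptotics for $E_\Omega$ were known, even for a ball.

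### 1.2 New results

The relevant microscopic length is
$$\lambda=\max\{(gN)^{-1/3},\ (g^3q^2N)^{-1/5},\ N^{-1/2}\}.\tag{1.1}$$
The three entries are the width of one subband, the Thomas–Fermi width, and the spacing of $N$ points on a surface.

**Theorem 1 (all couplings).** For all $n,g>0$ and all $q$, the limit
$$e(n,g,q)=\lim_{N\to\infty}\frac{E_{B_\varrho}(N,g,q)-gN^2/(8\pi\varrho)}{4\pi\varrho^2},\qquad 4\pi\varrho^2n=N,$$
over balls $B_\varrho$ exists. It satisfies $e(n,g,q)=n^2e(1,g/\sqrt n,q)$. There are $C,\lambda_0>0$, depending only on $\Omega$, such that whenever $\lambda\le\lambda_0$,
$$\boxed{\ \Big|E_\Omega(N,g,q)-\frac{gN^2}{2\,\mathrm{Cap}(\Omega)}-\int_{\partial\Omega}e(N\sigma,g,q)\,dS\Big|\le C\,gN^2\lambda^{1+1/66}.\ }$$
In a ground state, the expected fraction of particles farther than $u\lambda$ from $\partial\Omega$ is at most $Cu^{-1/2}$.

The natural size of the surface integral is $gN^2\lambda$. The theorem includes the case $g\asymp\sqrt N$, where the confinement, Fermi and exchange-correlation energies all have the same scale.

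Next we identify $e$ when correlations are weak. Let $\gamma\ge0$ be an operator on $L^2(0,\infty)$ with density $\rho_\gamma$. With the Dirichlet condition at $0$, put
$$F_\gamma(z)=\int_z^\infty\rho_\gamma,\qquad \mathcal S(\gamma)=\operatorname{Tr}(-\partial_z^2\gamma)+\frac{2\pi}q\operatorname{Tr}\gamma^2+\frac g2\int_0^\infty F_\gamma^2 .$$
Let $e_{\rm SP}(n)$ be the minimum of $\mathcal S$ subject to $\operatorname{Tr}\gamma=n$. All minimizers have the same field, which we call $F_n$. This is the Hartree subband model of [14], in the variational form used in [3]. For $q=\infty$ it is the half-line problem of [1], and $e_{\rm SP}(n)=c_Bg^{2/3}n^{5/3}$ with
$$c_B=\min_{\phi\in H^1_0(\mathbb R_+),\ \|\phi\|_2=1}\Big\{\int|\phi'|^2+\frac12\iint\min(z,z')\,\phi(z)^2\phi(z')^2\Big\}.$$

**Theorem 2 (derivation of the subband model).** For all $n,g,q$,
$$e_{\rm SP}(n)-\frac{g\,n^{3/2}}{\sqrt{8\pi}}\le e(n,g,q)\le e_{\rm SP}(n).\tag{1.2}$$
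Hence, if $\lambda\to0$ and $N\lambda^2\to\infty$, the second term of $E_\Omega$ is $(1+o(1))\int_{\partial\Omega}e_{\rm SP}(N\sigma)$. In particular, for fixed $g$ and fixed $q<\infty$,
$$E_\Omega=\frac{gN^2}{2\,\mathrm{Cap}(\Omega)}+\frac59\Big(\frac{15\pi^2g}{2q}\Big)^{2/5}N^{9/5}\int_{\partial\Omega}\sigma^{9/5}+o(N^{9/5}).$$
For bosons with fixed $g$,
$$E_\Omega=\frac{gN^2}{2\,\mathrm{Cap}(\Omega)}+c_B\,g^{2/3}N^{5/3}\int_{\partial\Omega}\sigma^{5/3}+O(N^{5/3-1/198}).$$

The next theorem describes the layer itself. It also covers the Schrödinger–Poisson system at temperature $\tau\ge0$. By a solution of that system we mean a minimizer of
$$\operatorname{Tr}(-\Delta\gamma)+\frac g2\int\rho_\gamma V-\tau\,\mathrm{Ent}(\gamma),\qquad -\Delta V=\rho_\gamma,\quad\operatorname{Tr}\gamma=N.\tag{1.3}$$
For Fermi–Dirac statistics, $0\le\gamma\le1$ acts on $L^2(\Omega;\mathbb C^q)$ with $q<\infty$, and $\mathrm{Ent}=-\operatorname{Tr}[\gamma\log\gamma+(1-\gamma)\log(1-\gamma)]$. For Boltzmann statistics, $\gamma\ge0$ acts on $L^2(\Omega)$, $\mathrm{Ent}=-\operatorname{Tr}\gamma\log(\gamma/N)$, and we set $q=N$ in all formulas.

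We consider two boundary conditions for $V$:

* *free:* $V=G*\rho$, and $\sigma$ is the equilibrium density;
* *grounded:* $V|_{\partial\Omega}=0$, and $\sigma$ denotes the constant $1/|\partial\Omega|$.

Let $\operatorname{dist}x$ be the distance from $x$ to the boundary, and $\pi x$ the nearest boundary point. Set $\mathbf F_*(x)=F_{N\sigma(\pi x)}(\operatorname{dist}x)\,\nabla\!\operatorname{dist}x$ in a fixed tubular neighborhood of the boundary, and $\mathbf F_*=0$ elsewhere.

**Theorem 3 (the profile).** Put
$$\eta=\lambda^{1/66}+(N\lambda^2)^{-1/2}+\tau\big(q/(gN^2\lambda)\big)^{2/5},$$
omitting the last term when $\tau=0$. If $\eta\le\eta_0(\Omega)$, then
$$\frac1{N^2\lambda}\int_\Omega|\nabla V-\mathbf F_*|^2\le C(\Omega)\,\eta$$
in each of the following cases.

(a) $V=G*\rho$, where $\rho$ is the density of a ground state of $H$, and $\tau=0$.

(b) $V$ comes from a minimizer of (1.3), with either statistics and either boundary condition.

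In case (b), the minimum of (1.3) is $\int_{\partial\Omega}e_{\rm SP}(N\sigma)+O(\eta\,gN^2\lambda)$, plus $gN^2/(2\,\mathrm{Cap}(\Omega))$ in the free case.

This answers the geometric question of [1]: to leading order the charge spreads uniformly along a grounded wall, and it follows the equilibrium measure in free space. The Boltzmann model depends only on $gN$. The scaling of [1] is $gN=\varepsilon^{-3}$ and $\tau=1$, for which $\eta\to0$ when $N$ is taken large enough.

Finally, let $E^{\rm cl}_\Omega(N)$ be the minimum of $\sum_{i<j}G(x_i-x_j)$ over $\overline\Omega^N$. By the minimum principle it is attained on $(\partial\Omega)^N$.

**Theorem 4 (strong coupling and Thomson's problem).** There is a universal constant $c_W$ such that
$$E^{\rm cl}_\Omega(N)=\frac{N^2}{2\,\mathrm{Cap}(\Omega)}+c_WN^{3/2}\int_{\partial\Omega}\sigma^{3/2}+O(N^{3/2-1/132}).$$
The same expansion holds for $E_\Omega/g$, with error $o(N^{3/2})$, if $N\to\infty$ and $g/\sqrt N\to\infty$.

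Given the universal optimality theorem of [12], stated in Section 6, we have $c_W=\zeta_\triangle(1)/(8\pi)$. Here $\zeta_\triangle(s)$ is the analytic continuation of $\sum_{v\ne0}|v|^{-s}$ over the triangular lattice of covolume one.

On the unit sphere this reads
$$\min\sum_{i<j}|x_i-x_j|^{-1}=\frac{N^2}2+\frac{\zeta_\triangle(1)}{4\sqrt\pi}N^{3/2}+O(N^{3/2-1/132}),$$
which is the Coulomb case of the Kuijlaars–Saff conjecture, with a rate. The preprint [12] is used only for the value of $c_W$. The error exponents are not optimized.

### 1.3 Method and standard tools

The main difficulty is to build correlated fermionic trial states along a curved wall without creating long-range charge fluctuations. Lemma 5 glues fermionic states with overlapping supports. Lemma 6 uses random planes to turn a state with good Yukawa energy into one with good Coulomb energy and exactly the same density.

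Comparison with Yukawa potentials and averaged localization go back to [15, 16]. Localization in Fock space is described in [17]. The use of the indirect energy follows [6]. The exponential law for Poisson planes is classical in stochastic geometry.

We use the IMS localization formula and the following facts [18, 19, 20]. In the first three, $\gamma$ is a one-body density matrix with $0\le\gamma\le1$ and density $\rho$.

* *Lieb–Thirring and Hoffmann-Ostenhof.* In $\mathbb R^3$, $\operatorname{Tr}(-\Delta\gamma)\ge cq^{-2/3}\int\rho^{5/3}$. In any dimension, and for any $\gamma\ge0$, $\operatorname{Tr}(-\Delta\gamma)\ge\int|\nabla\sqrt\rho|^2$.
* *Berezin–Li–Yau.* If $\gamma$ is supported in $A\subset\mathbb R^2$, then $\operatorname{Tr}(-\Delta\gamma)\ge2\pi(\operatorname{Tr}\gamma)^2/(q|A|)$.
* *Quasi-free states.* Each trace-class $\gamma$ is the density matrix of a state on Fock space whose pair density is at most $\rho\otimes\rho$.
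* *Lieb–Oxford.* $\langle\sum_{i<j}G(x_i-x_j)\rangle\ge\frac12\iint G\rho\rho-C\int\rho^{4/3}$.
* *Sharp one-dimensional Lieb–Thirring.* $\operatorname{Tr}(-\partial_z^2-v)_-^2\le\frac8{15\pi}\int v_+^{5/2}$.

## 2. Gluing and decorrelating states

### 2.1 Units and notation

Measure lengths in units of $\lambda$ and energies in units of $gN^2\lambda^3$. Set
$$L=1/\lambda,\qquad m=1/(N\lambda^2),\qquad h^2=1/(gN\lambda^3).$$
The Hamiltonian becomes $mh^2\sum-\Delta_i+m^2\sum_{i<j}G(x_i-x_j)$ on $\Omega_L=L\Omega$, with $mN=L^2$. By (1.1),
$$h\le1,\qquad m\le1,\qquad h^3\le mq.\tag{2.1}$$
From now on $L$ and $(h,m,q)$ are independent parameters subject to (2.1). **All constants are independent of them.**

Let $\Sigma=\partial\Omega_L$ and $\mu=\sigma(x/L)\,dS$, a measure of mass $L^2$. The letter $s$ denotes a surface density in a fixed compact subinterval of $(0,\infty)$. In these units the subband functional is
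$$\mathcal S(\gamma)=\mathcal T(\gamma)+\tfrac12\int F_\gamma^2,\qquad\mathcal T(\gamma)=h^2\operatorname{Tr}(-\partial_z^2\gamma)+\frac{2\pi h^2}{mq}\operatorname{Tr}\gamma^2 .$$
We write $e(s)$ and $e_{\rm SP}(s)$ for the rescaled surface energies. Multiplying them by $gN^2\lambda$ gives the original ones at $n=Ns$.

A *state* $\Gamma$ is a density operator on the fermionic Fock space over $L^2(\mathbb R^3;\mathbb C^q)$ that commutes with the particle number. We require bounded support, finite kinetic energy and a finite second moment of the particle number. Let $\gamma$ be its one-body density matrix. Let $\rho$ be $m$ times its density, and $\rho^{(2)}$ be $m^2$ times its density of ordered pairs.

For $0<R\le\infty$ put $Y_R(x)=e^{-|x|/R}G(x)$ and
$$T=mh^2\operatorname{Tr}(-\Delta\gamma),\qquad P_R=\tfrac12\iint Y_R\,\rho^{(2)},\qquad D_R(\nu)=\tfrac12\iint Y_R\,d\nu\,d\nu,$$
$$\Phi_R(\Gamma)=T+P_R-D_R(\rho),\qquad\mathcal E_R(\Gamma;\mu)=\Phi_R(\Gamma)+D_R(\rho-\mu).$$
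Thus $\mathcal E_R=T+P_R-\int(Y_R*\mu)\rho+D_R(\mu)$ is affine in $\Gamma$.

If $\sigma$ is the equilibrium density, then $G*\mu=\mathsf cL$ on $\overline{\Omega_L}$, where $\mathsf c=1/\mathrm{Cap}(\Omega)$. The rescaled ground state energy $E_N$ therefore satisfies
$$E_N-\mathsf cL^3/2=\inf\{\mathcal E_\infty(\Gamma;\mu):\Gamma\text{ is an $N$-particle state in }\overline{\Omega_L}\}.\tag{2.2}$$

For $a<R$, the kernel $W=Y_R-Y_a$ is nonnegative and positive definite, and $W(0)\le1/(4\pi a)$. Expanding the nonnegative $W$-energy of $m\sum\delta_{x_i}-\omega$ gives, for any finite measure $\omega$,
$$P_R-P_a\ge\int(W*\omega)\rho-(D_R-D_a)(\omega)-\frac m{8\pi a}\int\rho.\tag{2.3}$$
Taking $\omega=\rho$ gives
$$\mathcal E_\infty(\Gamma;\mu)\ge\mathcal E_a(\Gamma;\mu)+(D_\infty-D_a)(\rho-\mu)-\frac m{8\pi a}\int\rho.\tag{2.4}$$
Since $Y_1*\mu\le C$, the choice $a=1$ yields, for $k\ge0$,
$$\mathcal E_\infty(\Gamma;k\mu)\ge T+(D_\infty-D_1)(\rho-k\mu)-C(1+k)\int\rho.\tag{2.5}$$

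### 2.2 Two lemmas

For real $\chi$ with $\chi^2\le1$, let $\Gamma|\chi$ denote the localized state. It has one-body matrix $\chi\gamma\chi$ and pair density $(\chi^2\otimes\chi^2)\rho^{(2)}$. The next proof, applied to a single state, constructs it.

**Lemma 5 (gluing).** Let $\Gamma_1,\dots,\Gamma_k$ be states and let $\sum\chi_\alpha^2\le1$. Assume each $\Gamma_\alpha|\chi_\alpha$ has finite kinetic energy. Then there is a state $\Gamma$ with $\gamma=\sum\chi_\alpha\gamma_\alpha\chi_\alpha$ and
$$\Phi_R(\Gamma)\le\sum_\alpha\Phi_R(\Gamma_\alpha|\chi_\alpha)\qquad(0<R\le\infty).$$

*Proof.* Adding the vacuum as one more state, assume $\sum\chi_\alpha^2=1$. The map $f\mapsto(\chi_\alpha f)_\alpha$ embeds the one-particle space $\mathfrak h$ isometrically in $\bigoplus_\alpha\mathfrak h$. Take the product state $\bigotimes\Gamma_\alpha$ on the Fock space over this sum, and restrict it to the image of $\mathfrak h$. This defines $\Gamma$, whose annihilation operators are $a(x)=\sum\chi_\alpha(x)a_\alpha(x)$.

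Each factor conserves particle number. Only terms with matching creation and annihilation indices therefore contribute to the reduced density matrices. With $\tilde\gamma_\alpha=\chi_\alpha\gamma_\alpha\chi_\alpha$, this gives $\gamma=\sum\tilde\gamma_\alpha$ and
$$\rho^{(2)}-\rho\otimes\rho=\sum_\alpha(\chi_\alpha^2\otimes\chi_\alpha^2)\big(\rho_\alpha^{(2)}-\rho_\alpha\otimes\rho_\alpha\big)-m^2\sum_{\alpha\ne\beta}\operatorname{tr}_{\mathbb C^q}\tilde\gamma_\alpha(x',x)\tilde\gamma_\beta(x,x').$$
Integrate against $Y_R(x-x')$. Each term of the last sum becomes a positive multiple of
$$\int\widehat Y_R(p)\operatorname{Tr}\big(\tilde\gamma_\alpha e^{ipx}\tilde\gamma_\beta e^{-ipx}\big)\,dp\ge0.\qquad\square$$

**Lemma 6 (decorrelation).** For each state $\Gamma$ and all $r,w>0$, there is a state $\Gamma'$ with the same density such that
$$\Phi_\infty(\Gamma')\le\Phi_r(\Gamma)+\frac{\pi^2h^2}{2rw}\int\rho+\frac{2w}rD_r(\rho).$$

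*Proof.* Take a Poisson process of pairs $(\omega,t)\in S^2\times\mathbb R$ with intensity $(2/r)\,d\omega\,dt$, where $d\omega$ is the uniform probability measure. Let $\theta$ rise linearly from $0$ to $\pi/2$ on $[0,w]$ and be constant on either side.

Each pair gives two functions, $\cos\theta(x\cdot\omega-t)$ and $\sin\theta(x\cdot\omega-t)$. Keep the finitely many pairs for which they are nonconstant on a fixed ball containing the support of $\Gamma$. Let $\chi_\alpha$ run over all products with one factor from each pair. On that ball,
$$\sum\chi_\alpha^2=1,\qquad\mathbb E\sum|\nabla\chi_\alpha|^2=\frac2r\int\theta'^2=\frac{\pi^2}{2rw}.$$
Moreover $K(x,x'):=\sum\chi_\alpha(x)^2\chi_\alpha(x')^2$ equals $\prod(1-v)$, where
$$v=p(1-p')+p'(1-p),\qquad p=\sin^2\theta(x\cdot\omega-t),\quad p'=\sin^2\theta(x'\cdot\omega-t).$$

The function $\sin^2\theta$ is the distribution function of a random variable $\xi\in[0,w]$. If $\xi'$ is an independent copy, then $v$ is the probability that $t$ lies between $x\cdot\omega-\xi$ and $x'\cdot\omega-\xi'$. Hence
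$$|(x-x')\cdot\omega|\le\int v\,dt\le|(x-x')\cdot\omega|+w.$$
Now $\mathbb EK=\exp(-\frac2r\iint v\,d\omega\,dt)$ and $\int|x\cdot\omega|\,d\omega=|x|/2$. Therefore
$$e^{-2w/r}\,Y_r\le G\,\mathbb EK\le Y_r.$$
By the IMS formula,
$$\mathbb E\sum_\alpha\Phi_\infty(\Gamma|\chi_\alpha)\le T+\frac{\pi^2h^2}{2rw}\int\rho+P_r-e^{-2w/r}D_r(\rho).$$
Choose a realization for which the sum is at most its mean, and apply Lemma 5 with every $\Gamma_\alpha=\Gamma$. $\square$

## 3. The flat problem

Let $r$ be large, and fix the scales
$$\ell=r^3,\qquad R=r^6,\qquad\Lambda=r^9,\qquad M=r^{16},\qquad\varepsilon=r^{-3/2}.$$

Write $x=(y,z)\in\mathbb R^2\times\mathbb R$. Since $\int Y_a\,dy=\frac a2e^{-|z|/a}$, the Yukawa energy per unit area of a measure $\nu(dz)$ is
$$d_a(\nu)=\frac a4\iint e^{-|z-z'|/a}\,d\nu\,d\nu.$$
The kernel $\frac R2e^{-|z|/R}$ inverts $-\partial_z^2+R^{-2}$, so
$$\Big(\int f\,d\nu\Big)^2\le2d_R(\nu)\int\big(f'^2+R^{-2}f^2\big).\tag{3.1}$$

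A *sample* is a compact set $A\subset\mathbb R^2$ together with a state supported in $A\times[0,\Lambda]$. Let $A'$ be the $\Lambda$-neighborhood of $A$. Define the quantities per unit area
$$t=\frac T{|A'|},\qquad p_a=\frac{P_a}{|A'|},\qquad\bar\rho(z)=\frac1{|A'|}\int\rho\,dy,$$
$$n=\int\bar\rho,\qquad F(z)=\int_z^\infty\bar\rho,\qquad\varphi_a=t+p_a-d_a(\bar\rho).$$
Our approximation to $e(s)$ is
$$e_r(s)=\inf_{\rm samples}\big[\varphi_R+d_R(\bar\rho-s\delta_0)\big]=\frac{s^2R}4+\inf_{\rm samples}\Big[t+p_R-\frac{sR}2\int e^{-z/R}\bar\rho\Big].\tag{3.2}$$

**A trial state.** Let $\gamma=\sum n_j|u_j\rangle\langle u_j|$ have finite rank and trace $s$, with orthonormal $u_j\in H_0^1(0,\Lambda)$. We claim that
$$e_r(s)\le\mathcal S(\gamma).\tag{3.3}$$
Consider the projection
$$\Pi=\sum_j\mathbf 1\big(-\Delta_y\le4\pi n_j/(mq)\big)\otimes|u_j\rangle\langle u_j|\otimes1_{\mathbb C^q}.$$
Take the quasi-free state of $\chi\Pi\chi$, where $\chi(y)$ cuts off to a large disc over a unit distance. As the disc grows, $t\to\mathcal T(\gamma)$, $\bar\rho\to\rho_\gamma$ and $\limsup p_R\le d_R(\rho_\gamma)$. By the Fourier transform, $d_R(\rho_\gamma-s\delta_0)\le\frac12\int_0^\infty F_\gamma^2$. This proves (3.3). If $q=\infty$, use finitely many spin states and let their number grow.

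In particular, occupy equally the first $J=\max\{1,\lceil(mq)^{-1/3}\rceil\}$ Dirichlet modes of $(0,1)$. By (2.1), $h^2J^2+h^2/(mqJ)\le C$. Thus
$$e_r(s)\le C,\qquad e_{\rm SP}(s)\le C.\tag{3.4}$$

**Lemma 7 (thin layers of prescribed density).** We have $|e_r|\le C$, and $e_r$ is Lipschitz with constant $CR$.

Let $s\le s'\le(1+2\varepsilon)s$. There are a state supported in some $A\times[0,3\ell]$ and a bounded set $A'$ containing the $\Lambda/2$-neighborhood of $A$, such that the quantities per unit area of $A'$ satisfy $n=s'$ and
$$\varphi_r+\tfrac12\int_0^\infty F^2\le e_r(s)+Cr^{-1/2},\tag{3.5}$$
$$t+\tfrac12\int_0^\infty F^2\le e_r(s)+\sqrt{ms^3/(8\pi)}+Cr^{-1/2}.\tag{3.6}$$

*Proof. Step 1: a priori bounds.* For any sample, use (2.3) with $\omega=\mathbf 1_{A'}(y)\bar\rho(z)$. Since $W\ge0$, we have $(D_R-D_a)(\omega)\le|A'|\,(d_R-d_a)(\bar\rho)$. On $A\times\mathbb R$, replacing $A'$ by $\mathbb R^2$ changes $W*\omega$ by at most $nRe^{-\Lambda/R}$. Hence, for $a<R$,
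$$\varphi_R\ge\varphi_a-\frac{mn}{8\pi a}-n^2Re^{-\Lambda/R},\qquad\varphi_a\ge t-\frac{an^2}4.\tag{3.7}$$

Put $\nu=\bar\rho-s\delta_0$. In (3.1) take $f=1$ on $[0,\Lambda]$, decaying exponentially at rate $1/R$ outside. This gives $(n-s)^2\le C\varepsilon^2d_R(\nu)$. With $a=1$ in (3.7), we obtain
$$\varphi_R+d_R(\nu)\ge t+\tfrac12d_R(\nu)-C.$$
So $|e_r|\le C$. By (3.2), $e_r(s)-s^2R/4$ is concave. It is $O(R)$ on a slightly larger interval of densities, which gives the Lipschitz bound.

Fix a sample within $1/r$ of the infimum. It has $t+d_R(\nu)\le C$ and $|n-s|\le C\varepsilon$. Use (3.1) with $f=\min(z_+/\ell,1)$ for $z\le\Lambda$, continued with exponential decay as before. This gives $\int_\ell^\infty\bar\rho\le C\varepsilon$.

*Step 2: truncation.* Localize with a cosine cutoff $\zeta(z)$ that equals $1$ for $z\le\ell$ and $0$ for $z\ge2\ell$. Mark the new quantities with a tilde. Then
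$$\tilde t\le t+C\ell^{-2},\qquad\tilde p_a\le p_a,\qquad d_a(\bar\rho)-d_a(\zeta^2\bar\rho)\le Ca\varepsilon,\qquad\tilde n=s+O(\varepsilon).$$

Let $I=\int_0^\infty\tilde F^2$. Take $f(z)=\int_0^{z_+}\tilde F$ for $z\le2\ell$, again continued with exponential decay. Then $0\le f\le(2\ell I)^{1/2}$, and
$$\int f\,d\nu\ge\int f\zeta^2\bar\rho=I,\qquad\int(f'^2+R^{-2}f^2)\le I(1+C\ell/R).$$
By (3.1), $I/2\le d_R(\nu)+C\ell/R$. Together with (3.7), this shows that for all $a\le2r$,
$$\tilde\varphi_a+\tfrac12I\le e_r(s)+\frac{mn}{8\pi a}+Cr^{-1/2}.\tag{3.8}$$
The choice $a=\sqrt{m/(2\pi n)}$ and the bound $\tilde\varphi_a\ge\tilde t-an^2/4$ give (3.6) for the truncated state.

*Step 3: adjusting the density.* Dilate the truncated state, $A$ and $A'$ by $\beta=(\tilde n/s')^{1/2}=1+O(\varepsilon)$. The density becomes $s'$. The quantities $\tilde t$ and $I$ are multiplied by $\beta^{-4}$ and $\beta^{-3}$. The new value of $\varphi_r-t$ is $\beta^{-3}(\tilde\varphi_{r/\beta}-\tilde t)$.

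By (3.8) and the bound $\tilde\varphi_a\ge\tilde t-an^2/4$, we have $|\tilde\varphi_{r/\beta}-\tilde t|\le Cr$. So the powers of $\beta$ cost at most $Cr\varepsilon=Cr^{-1/2}$. Thus (3.6) persists, and (3.8) with $a=r/\beta$ gives (3.5). $\square$

## 4. The curved boundary

Assume $L\ge r^{33}$. In Propositions 8 and 9, $\sigma$ may be any smooth positive probability density on $\partial\Omega$. Put
$$\mathcal I_r=\int_{\partial\Omega}e_r(\sigma)\,dS.$$

### 4.1 Cells

Let $b=\ell$ or $b=M$, so that $b^2/L\le1/r$. Choose a maximal $b$-separated set $\{x_\alpha\}\subset\Sigma$. It has $O(L^2/b^2)$ points. Let $V_\alpha\subset\mathbb R^3$ be its Voronoi cells, and put $s_\alpha=\sigma(x_\alpha/L)$.

Normalize the functions $(1-\operatorname{dist}(x,V_\alpha)/r)_+$ to obtain functions $\Theta_\alpha$ with $\sum\Theta_\alpha^2=1$. Within distance $5b$ of $\Sigma$, the function $\Theta_\alpha$ is supported in $B(x_\alpha,8b)$. In that region the overlap is therefore bounded and $|\nabla\Theta_\alpha|\le C/r$.

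Use Cartesian coordinates $(y,z)$ at $x_\alpha$, with $z$ along the inner normal $\mathbf n_\alpha$. In $B(x_\alpha,20b)$, the surface is a graph $z=\psi_\alpha(y)$ with
$$|\psi_\alpha|\le\delta:=Cb^2/L,\qquad|\nabla\psi_\alpha|\le Cb/L.$$

The convex polygon $Q_\alpha=\{y:(y,0)\in V_\alpha\}$ contains the disc of radius $b/2$ and lies in the disc of radius $2b$. The nearby faces of $V_\alpha$ make an angle $O(b/L)$ with $\mathbf n_\alpha$. So the horizontal sections of $V_\alpha$ in this ball lie between the dilates $(1\pm Cb/L)Q_\alpha$. Consequently, in this ball:

* $\Theta_\alpha=0$ if $\operatorname{dist}(y,Q_\alpha)\ge2r$;
* $\Theta_\alpha=1$ if $\operatorname{dist}(y,Q_\alpha^c)\ge2r$;
* $|\Sigma\cap V_\alpha|=|Q_\alpha|+O(b)$.

### 4.2 Lower bound

**Proposition 8.** Every state in $\overline{\Omega_L}$ with $\int\rho=L^2$ satisfies $\mathcal E_\infty(\Gamma;\mu)\ge L^2(\mathcal I_r-C/r)$.

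*Proof.* By (2.4) it suffices to bound $\mathcal E_R$. Take $b=M$. Put $\chi_\alpha=\Theta_\alpha\zeta$, where $\zeta$ is a cosine cutoff going from $1$ to $0$ as the distance to $\Sigma$ goes from $\Lambda/4$ to $\Lambda/2$. The IMS formula and $Y_R\ge0$ give
$$(T+P_R)(\Gamma)\ge\sum_\alpha(T+P_R)(\Gamma|\chi_\alpha)-CL^2/r^2.$$
Shift $z$ in each cell so that $0\le\psi_\alpha\le2\delta$. Then $\Gamma|\chi_\alpha$ is a sample whose base $A_\alpha$ is the $2r$-neighborhood of $Q_\alpha$.

The measure $\mu$ gives mass at most $Cu^2$ to any ball of radius $u$. So the part of $\mu$ at distance at least $\Lambda/4$ from $x$ contributes at most $C/r$ to $Y_R*\mu(x)$. In particular, $Y_R*\mu\le C/r$ wherever $\zeta<1$.

On the graph, the density of $\mu$ with respect to $dy$ is $s_\alpha+O(M/L)$. On the support of $\Gamma|\chi_\alpha$ we therefore have
$$Y_R*\mu\le\Big(s_\alpha+\frac{CM}L\Big)\frac R2e^{-(z-2\delta)/R}+\frac Cr\le\frac{s_\alpha R}2e^{-z/R}+\frac Cr .$$
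For $x\in\Sigma$, tangent coordinates at $x$ give $|x-x'|\le(1+CM/L)|y'|$ for the points $x'$ of the graph with $|y'|\le M$. Hence $Y_R*\mu(x)\ge\sigma(x/L)R/2-C/r$.

Using (3.2) in each cell, we obtain
$$\mathcal E_R\ge\sum_\alpha|A'_\alpha|\Big(e_r(s_\alpha)-\frac{s_\alpha^2R}4\Big)+\frac R4\int_\Sigma\sigma(x/L)^2\,dS-\frac{CL^2}r.$$
Here $|A_\alpha'|=|\Sigma\cap V_\alpha|+O(M\Lambda)$. By Lemma 7, replacing the sum by a surface integral costs at most $CL^2(R\Lambda/M+RM/L)\le CL^2/r$. The terms containing $R/4$ then cancel. $\square$

### 4.3 Upper bound

**Proposition 9.** Let $1\le\kappa\le1+\varepsilon$. There is a state $\Gamma'$ in $\overline{\Omega_L}$ with $\mathcal E_\infty(\Gamma';\kappa\mu)\le L^2(\mathcal I_r+Cr^{-1/2})$.

*Proof. Step 1: local states.* Take $b=\ell$, and shift $z$ so that $-2\delta\le\psi_\alpha\le0$. Apply Lemma 7 with $s=s_\alpha$ and $s'=s'_\alpha:=(1+2\varepsilon)s_\alpha$. Denote the resulting quantities by $t_\alpha,p_{r,\alpha},\varphi_{r,\alpha},\bar\rho_\alpha,F_\alpha$. Note that $F_\alpha(z)=s_\alpha'$ for $z\le0$.

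Let $\Gamma_\alpha$ be the uniform mixture of the horizontal translates of this state by $-u$, for $u\in A'$. If $|y|\le\Lambda/2$, then $A-y\subset A'$. For such $y$, the density of $\Gamma_\alpha$ is therefore exactly $\bar\rho_\alpha(z)$. Likewise, its kinetic energy density and its pair energy density $\frac12\int Y_r(x-x')\rho^{(2)}(x,x')\,dx'$ integrate in $z$ to $t_\alpha$ and $p_{r,\alpha}$.

*Step 2: gluing.* Define $\chi_\alpha(y)\ge0$ by requiring that $s_\alpha'\chi_\alpha^2\,dy$ be the vertical projection of $\kappa\Theta_\alpha^2\mu$. Then $|\nabla\chi_\alpha|\le C/r$ and
$$(1-C\varepsilon)\,\Theta_\alpha(y,\psi_\alpha(y))^2\le\chi_\alpha(y)^2\le(1-\varepsilon/2)\,\Theta_\alpha(y,\psi_\alpha(y))^2.\tag{4.1}$$
Regard $\chi_\alpha$ as a function on $\{|y|\le3\ell,\ \psi_\alpha(y)\le z\le4\ell\}$, extended by zero. On the support of $\Gamma_\alpha$ it depends only on $y$.

For $x=(y,z)$ in this region, the point $(y,\psi_\alpha(y))$ is within $C\ell^2/L$ of $\pi x$. Since $\ell^2/L\ll\varepsilon$, (4.1) gives $\sum\chi_\alpha^2\le1$. Lemma 5 now produces a state $\Gamma$ in $\overline{\Omega_L}$ with
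$$\rho=\sum_\alpha\chi_\alpha^2\,\bar\rho_\alpha(z),\qquad\int\rho=\kappa L^2.$$

*Step 3: the mean field.* Put $a_\alpha=\int\chi_\alpha^2\,dy$ and
$$\mathbf F=\sum_\alpha\chi_\alpha^2\,F_\alpha(z)\,\mathbf n_\alpha.$$
The negative divergence of the $\alpha$-th term is $\chi_\alpha^2\bar\rho_\alpha-\kappa\Theta_\alpha^2\mu$; the second part comes from the jump across $\Sigma$. So $-\operatorname{div}\mathbf F=\rho-\kappa\mu$ exactly. The field $\nabla G*(\rho-\kappa\mu)$ is thus the orthogonal projection of $\mathbf F$ onto gradients. By convexity,
$$D_\infty(\rho-\kappa\mu)\le\tfrac12\int|\mathbf F|^2\le\sum_\alpha a_\alpha\Big(\tfrac12\int_0^\infty F_\alpha^2+C\delta\Big).\tag{4.2}$$

*Step 4: the short-range energy.* By Step 1,
$$T(\Gamma_\alpha|\chi_\alpha)=a_\alpha t_\alpha+h^2s'_\alpha\int|\nabla\chi_\alpha|^2dy\le a_\alpha t_\alpha+C\ell^2/r^2,\tag{4.3}$$
and $P_r(\Gamma_\alpha|\chi_\alpha)\le a_\alpha p_{r,\alpha}$. Also
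$$a_\alpha d_r(\bar\rho_\alpha)-D_r(\chi_\alpha^2\bar\rho_\alpha)\le C\iint\chi_\alpha(y)^2\big(1-\chi_\alpha(y')^2\big)Y_r(y-y',0)\,dy\,dy'\le C(\varepsilon r\ell^2+r^2\ell).$$
The term $\varepsilon r\ell^2$ comes from the points $y'$ at least $2r$ inside $Q_\alpha$, where $1-\chi_\alpha^2\le C\varepsilon$. The term $r^2\ell$ comes from the remaining $y'$: the polygon has perimeter $O(\ell)$, and $Y_r(\cdot,0)$ has mass $r/2$ and decays on the scale $r$. Therefore
$$\Phi_r(\Gamma_\alpha|\chi_\alpha)\le a_\alpha\varphi_{r,\alpha}+C\ell^2r^{-1/2}.$$
We have $a_\alpha=|\Sigma\cap V_\alpha|+O(\varepsilon\ell^2)$. Summing with Lemma 5, (3.5) and (4.2) gives
$$\Phi_r(\Gamma)+D_\infty(\rho-\kappa\mu)\le L^2(\mathcal I_r+Cr^{-1/2}).$$

*Step 5: decorrelation.* By (4.2) and (3.6),
$$D_r(\rho)\le2D_\infty(\rho-\kappa\mu)+2D_r(\kappa\mu)\le CrL^2.$$
Apply Lemma 6 with $w=r^{-1/2}$. It keeps the density and replaces $\Phi_r$ by $\Phi_\infty$ at a cost of $CL^2r^{-1/2}$. $\square$

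### 4.4 Proof of Theorem 1

Let $\sigma$ be the equilibrium density. We first convert the state of Proposition 9, with $\kappa=1+\varepsilon$, into an $N$-particle state.

Since $\mathcal E_\infty$ is affine, some particle-number sector of $\Gamma'$ obeys the same bound. Say it has $kN$ particles, and put $I=P_\infty-k^2\mathsf cL^3/2$. Then
$$T+I+\tfrac12(k-\kappa)^2\mathsf cL^3\le L^2(\mathcal I_r+Cr^{-1/2}).$$
The sum $T+I$ is the energy $\mathcal E_\infty$ with background $k\mu$. So (2.5) gives $I\ge-Ck(1+k)L^2$. It follows that $|k-\kappa|\le CL^{-1/2}$, and hence $1\le k\le1+2\varepsilon$.

Trace out all but $N$ particles. The kinetic energy becomes $T/k$, and the interaction is at most $P_\infty/k^2$. Thus
$$E_N-\mathsf cL^3/2\le T+I/k^2\le T+I+C\varepsilon L^2.$$
Together with (2.2) and Proposition 8, this proves
$$\big|L^{-2}(E_N-\mathsf cL^3/2)-\mathcal I_r\big|\le Cr^{-1/2}\qquad(r_0\le r\le L^{1/33}).\tag{4.4}$$

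Apply (4.4) to the ball with boundary area $1/s$, for which $\mathcal I_r=e_r(s)/s$. Keep $(h,m,q)$ fixed, and let first $N\to\infty$ and then $r\to\infty$. This shows that the limit defining $e$ exists and that, uniformly on compact ranges of $s$,
$$|e(s)-e_r(s)|\le Cr^{-1/2}.\tag{4.5}$$
Every triple $(n,g,q)$ is covered: choose the units by (1.1), with $n$ in place of $N$. The scaling law follows by dilation. Now (4.4) and (4.5), with $r=L^{1/33}$, give the main estimate.

For a ground state, (2.5) gives
$$T+(D_\infty-D_1)(\rho-\mu)\le CL^2.\tag{4.6}$$
The kernel $G-Y_1$ inverts $-\Delta+\Delta^2$. Hence
$$\Big(\int f\,d(\rho-\mu)\Big)^2\le CL^2\int\big(|\nabla f|^2+|\Delta f|^2\big).$$
For $1\le u\le cL$, choose $f$ supported in $\Omega_L$ and rising smoothly from $0$ to $1$ between the distances $u/2$ and $u$ from $\Sigma$. The last integral is then at most $CL^2/u$, so $\int_{\operatorname{dist}>u}\rho\le CL^2u^{-1/2}$. The other values of $u$ follow by monotonicity, after enlarging $C$. $\square$

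## 5. The subband model

The functional $\mathcal S$ has a minimizer. Indeed, a minimizing sequence has bounded kinetic energy and is tight, because $zF_\gamma(z)^2\le\int F_\gamma^2$. So a subsequence converges in trace norm, and $\mathcal S$ is lower semicontinuous. For $q=\infty$, the Hoffmann-Ostenhof inequality reduces the problem to rank one, which gives the formula with $c_B$.

Comparing with the midpoint of $\gamma$ and a minimizer gives
$$\|F_\gamma-F_s\|_2^2\le4\big(\mathcal S(\gamma)-e_{\rm SP}(s)\big)\qquad\text{if }\operatorname{Tr}\gamma=s.\tag{5.1}$$
In particular $F_s$ is unique. Also $\mathcal S(c\gamma)\le\max(c,c^2)\,\mathcal S(\gamma)$. So $e_{\rm SP}$ is uniformly Lipschitz, and a small error in the trace can be corrected at proportional cost.

We need the following reduction; compare [3]. Let $0\le\gamma\le1$ be supported in $A\times[0,\infty)$, let $a\ge|A|$, and put $\bar\gamma=(m/a)\operatorname{Tr}_{y,\rm spin}\gamma$. Then
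$$T/a\ge\mathcal T(\bar\gamma).\tag{5.2}$$
To see this, write $\bar\gamma=\sum n_j|u_j\rangle\langle u_j|$. The $z$-derivatives give the first term of $\mathcal T$. Each operator $\langle u_j|\gamma|u_j\rangle$ on $L^2(A;\mathbb C^q)$ lies between $0$ and $1$ and has trace $an_j/m$. Applying Berezin–Li–Yau to each of them gives the second term.

### 5.1 Proof of Theorem 2

Finite-rank operators with compact support approximate $e_{\rm SP}(s)$, by an IMS cutoff, spectral truncation and normalization. So (3.3) and (4.5) give $e\le e_{\rm SP}$.

Conversely, (3.6) with $s'=s$ and (5.2) give
$$e_{\rm SP}(s)\le e_r(s)+\sqrt{ms^3/(8\pi)}+Cr^{-1/2}.$$
Let $r\to\infty$ and restore the units. This proves (1.2). With Theorem 1, it also proves the bosonic expansion.

For $q<\infty$ and any $v\ge0$, in the original units,
$$\operatorname{Tr}\big((-\partial_z^2-v)\gamma\big)+\frac{2\pi}q\operatorname{Tr}\gamma^2\ge-\frac q{8\pi}\operatorname{Tr}(-\partial_z^2-v)_-^2\ge-\frac q{15\pi^2}\int v^{5/2}.$$
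Take $v=(6\pi^2\rho_\gamma/q)^{2/3}$. It follows that $e_{\rm SP}(n)$ is at least the minimum of the convex functional
$$\frac35\Big(\frac{6\pi^2}q\Big)^{2/3}\int\rho^{5/3}+\frac g2\int F^2,\qquad F(z)=\int_z^\infty\rho,\quad\int\rho=n.\tag{5.3}$$
Its Euler–Lagrange equation $v'=-gF$ is solved by
$$v=v_0(1+z/z_0)^{-4},\quad F=n(1+z/z_0)^{-5},\quad v_0=\Big(\frac{15\pi^2gn^2}{2q}\Big)^{2/5},\quad z_0=\frac{4v_0}{gn}.$$
The minimum is $\frac59nv_0$.

We also have $e_{\rm SP}(n)\ge c_Bg^{2/3}n^{5/3}$. Together these two bounds give $e_{\rm SP}(N\sigma)\ge cgN^2\lambda$ when $N\lambda^2>1$. So the errors in Theorem 1 and (1.2) are of lower order when $\lambda\to0$ and $N\lambda^2\to\infty$.

It remains to show that (5.3) is asymptotically attained for fixed $g$ and $q$. In rescaled units, $h^3=mq$ and $h\to0$, and (5.3) takes its form with $g=q=1$. Approximate its minimizer by a compactly supported step function.

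On a step of length $b$ and height $\rho$, put $v=(6\pi^2\rho)^{2/3}$. Give the $j$-th Dirichlet mode of that step the occupation $\frac h{4\pi}\big(v-(h\pi j/b)^2\big)_+$. By Riemann sums, the mass tends to $b\rho$ and $\mathcal T$ tends to $\frac35b\rho v$. The masses of the steps determine $F$ up to an error that vanishes as the steps are refined. This gives the matching upper bound for each $s$. Dominated convergence, using (3.4), completes the proof. $\square$

### 5.2 Proof of Theorem 3

Use the rescaled units, with $r=L^{1/33}$. Then $r^{-1/2}+\sqrt m\le\eta$, and by (4.5) and (1.2),
$$|e_r-e_{\rm SP}|\le C\eta.$$
Put $\mathcal I=\int_{\partial\Omega}e_{\rm SP}(\sigma)$.

Let $0\le\gamma\le1$ be supported in $\overline{\Omega_L}$ with $\int\rho=L^2$. In the free case let $U=G*(\rho-\mu)$. In the grounded case let $U\in H_0^1(\Omega_L)$ solve $-\Delta U=\rho$. In both cases $\nabla U$ agrees on $\Omega_L$ with the rescaled $\nabla V$. Set
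$$\mathcal H(\gamma)=T+\tfrac12\int|\nabla U|^2.$$
This is the energy in (1.3), with the capacitor term subtracted in the free case.

*Step 1: the lower bound*
$$\mathcal H(\gamma)\ge L^2(\mathcal I-C\eta).\tag{5.4}$$
In the free case, apply Proposition 8 to the quasi-free state of $\gamma$, for which $\mathcal E_\infty\le\mathcal H(\gamma)$.

In the grounded case we may assume $\mathcal H(\gamma)\le CL^2$. Put $s=1/|\partial\Omega|$ and $\bar F(u)=|\Sigma|^{-1}\int_{\operatorname{dist}>u}\rho$. The function $f(x)=\int_0^{\min(\operatorname{dist}x,\,2\ell)}\bar F$ belongs to $H^1_0(\Omega_L)$, so
$$\tfrac12\int|\nabla U|^2\ge\int f\rho-\tfrac12\int|\nabla f|^2\ge\frac{|\Sigma|}2\Big(1-\frac{C\ell}L\Big)\int_0^{2\ell}\bar F^2.$$
In particular $\bar F(\ell)\le C\varepsilon$.

Localize $\gamma$ as in Proposition 8, but with $\zeta$ going from $1$ to $0$ between the distances $\ell$ and $2\ell$. Apply (5.2) in each cell with $a=|A_\alpha|$. Let $\bar\gamma$ be the average of the reduced operators, with weights proportional to $|A_\alpha|$.

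We have $\sum|A_\alpha|=|\Sigma|(1+O(r/M))$, and $|z-\operatorname{dist}x|\le C/r$ in each cell. Since $\mathcal T$ is convex,
$$\frac T{|\Sigma|}\ge\mathcal T(\bar\gamma)-\frac Cr,\qquad\int F_{\bar\gamma}^2\le\int_0^{2\ell}\bar F^2+\frac Cr,\qquad\operatorname{Tr}\bar\gamma=s+O(\varepsilon).$$
Hence $\mathcal H(\gamma)\ge|\Sigma|\,(e_{\rm SP}(s)-C/r)$, which gives (5.4).

*Step 2: a comparison state.* Let $\gamma_0$ be the one-body matrix of the glued state in Step 2 of Proposition 9, with $\kappa=1$. Let $U_0$ be its potential, and $\mathbf F$ the field constructed there. By (4.2), (4.3) and (3.6),
$$T(\gamma_0)+\tfrac12\|\mathbf F\|_2^2\le L^2(\mathcal I+C\eta).$$
For either boundary condition, $\nabla U_0$ is the orthogonal projection of $\mathbf F$ onto the relevant space of gradients. So the left side equals $\mathcal H(\gamma_0)+\frac12\|\mathbf F-\nabla U_0\|_2^2$. With (5.4), this gives
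$$\mathcal H(\gamma_0)\le L^2(\mathcal I+C\eta),\qquad\|\mathbf F-\nabla U_0\|_2^2\le C\eta L^2.$$

Next, (3.6), (5.2) and (5.1) give $\|F_\alpha-F_s\|^2_{L^2(\mathbb R_+)}\le C\eta$ whenever $|s-s_\alpha|\le C\varepsilon$. Consider a normal ray $x=p+u\,\mathbf n(p)$ with $p\in\Sigma$. Wherever the $\alpha$-th term of $\mathbf F$ can be nonzero,
$$\chi_\alpha^2=\Theta_\alpha(p)^2+O(\varepsilon),\qquad z=u+O(\ell^2/L),\qquad\mathbf n_\alpha=\mathbf n(p)+O(\ell/L).$$
Since $F_\alpha$ is bounded and monotone, a shift by $O(\ell^2/L)$ changes it by $O(\ell^2/L)$ in squared $L^2$ norm. Integrating over the rays, with bounded Jacobian, gives $\|\mathbf F-\mathbf F_*\|_2^2\le C\eta L^2$.

*Step 3: approximate minimizers.* Suppose that
$$\mathcal H(\gamma)\le L^2(\mathcal I+C\eta).\tag{5.5}$$
We have the identity
$$\mathcal H\big(\tfrac{\gamma+\gamma_0}2\big)=\tfrac12\mathcal H(\gamma)+\tfrac12\mathcal H(\gamma_0)-\tfrac18\|\nabla U-\nabla U_0\|_2^2.$$
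Apply (5.4) to the left side and use Step 2. This gives $\|\nabla U-\mathbf F_*\|_2^2\le C\eta L^2$, which is the claimed estimate. It remains to verify (5.5) in cases (a) and (b).

*Step 4: case (a).* By Theorem 1 and Lieb–Oxford,
$$\mathcal H(\gamma)\le L^2(\mathcal I+C\eta)+Cm^{2/3}\int\rho^{4/3}.$$
So it suffices to show $\int\rho^{4/3}\le CL^2$. Since $m<1$, (1.1) implies that $h^3=mq$ or $h=1$.

If $h^3=mq$, then Lieb–Thirring and (4.6) give $\int\rho^{5/3}\le CL^2$. The claim follows by Cauchy–Schwarz.

If $h=1$, then $\int|\nabla\sqrt\rho|^2\le CL^2$. Tile space by unit cubes $Q$. The kernel $Y_2-Y_1$ is strictly positive, so (4.6) gives
$$\sum_Q\Big(\int_Q\rho\Big)^2\le C(D_2-D_1)(\rho)\le C(D_\infty-D_1)(\rho-\mu)+CD_2(\mu)\le CL^2.$$
By Hölder and Sobolev,
$$\int_Q\rho^{4/3}\le C\Big(\int_Q\rho\Big)^{5/6}\Big(\int_Q|\nabla\sqrt\rho|^2+\rho\Big)^{1/2}.$$
Summing with Cauchy–Schwarz and $u^{5/3}\le u+u^2$ proves the claim.

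*Step 5: case (b).* A Boltzmann operator $\gamma$ corresponds to the admissible operator $\gamma\otimes N^{-1}1_{\mathbb C^N}$. In the other direction, one takes the trace over spin. Both operations preserve the energy.

For either statistics, $\mathrm{Ent}\ge0$. In the original units, the Gibbs variational principle and $\operatorname{Tr}_{L^2(\Omega)}e^{u\Delta}\le Cu^{-3/2}$ give
$$\tau\,\mathrm{Ent}(\gamma)\le\vartheta\operatorname{Tr}(-\Delta\gamma)+Cq\,\tau^{5/2}\vartheta^{-3/2}\qquad(\vartheta>0).$$
Choose $\vartheta=\eta$. The last term is then at most $C\eta\,gN^2\lambda$. Since $T\le\mathcal H$, a minimizer of (1.3) satisfies
$$(1-\eta)\mathcal H(\gamma)\le\mathcal H(\gamma_0)+C\eta L^2.$$
This gives (5.5). With (5.4), it also gives the expansion of the minimum. $\square$

## 6. Proof of Theorem 4

**The expansion.** The ratio $E_\Omega/g$ decreases to $E_\Omega^{\rm cl}$ as $g\to\infty$. For the upper bound, use a Slater determinant of narrow bumps near a minimizing configuration.

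It follows that $e(1,g,q)/g$ is nonincreasing in $g$. It is bounded below by (1.2). Call its limit $c_W$. By scaling,
$$e(n,g,q)=(c_W+o(1))\,gn^{3/2}\qquad\text{as }g/\sqrt n\to\infty.$$
If $g\ge\sqrt N$, then $\lambda=N^{-1/2}$, so Theorem 1 gives the quantum statement. Since its constant is independent of $g$, we may also divide by $g$ and let $g\to\infty$ at fixed $N$. This gives the classical expansion, which in turn shows that $c_W$ does not depend on $q$.

**The value of $c_W$.** Let $\triangle$ be the triangular lattice of covolume one. The main theorem of [12] states that, among locally finite planar configurations of density one, $\triangle$ minimizes the lower energy per particle for every nonnegative completely monotone function of squared distance.

The kernel $Y_R$ is such a function. By scaling, every periodic planar configuration of density $t$ therefore has Yukawa pair energy per unit area at least
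$$\Psi_R(t)=\frac t2\sum_{v\in\triangle\setminus0}Y_R(v/\sqrt t).\tag{6.1}$$
Each summand is a positive multiple of $t^{3/2}e^{-c/\sqrt t}$, so $\Psi_R$ is convex.

The heat kernel representation of $Y_R$ gives
$$2\Psi_R(1)-\frac R2=\int_0^\infty\frac{e^{-u/R^2}}{(4\pi u)^{3/2}}\Big(\sum_{v\ne0}e^{-|v|^2/4u}-4\pi u\Big)du.$$
By Poisson summation the integral converges absolutely at $R=\infty$. There it is the Mellin representation of $\zeta_\triangle(1)/(4\pi)$. Thus
$$\Psi_R(1)-R/4\longrightarrow\zeta_\triangle(1)/(8\pi)\qquad(R\to\infty).\tag{6.2}$$

*Upper bound.* Take $m=s=q=1$ and let $h\to0$, so that $e(1)\to c_W$. Test (3.2) with narrow bumps just above the points of $\triangle$ in a large disc. This gives $\limsup_{h\to0}e_r(1)\le\Psi_R(1)-R/4$. By (4.5) and (6.2), $c_W\le\zeta_\triangle(1)/(8\pi)$.

*Lower bound.* Take a minimizing configuration of $N$ points on the sphere of area $N$. Let $m=1$, and let $\mu$ be surface measure. On the sphere, $Y_R*\mu$ is a constant at most $R/2$. Inequality (2.3) also holds for classical configurations. With $\omega=\mu$ and $W=G-Y_R$, it gives
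$$c_W\ge\limsup_{N\to\infty}\frac{P_R}N-\frac R4-\frac1{8\pi R}.\tag{6.3}$$

Fix $R$ and a large $b$. Consider a spherical patch that projects onto a square of side $b$ in the tangent plane at its center, and rotate it uniformly at random. Let $k$ be the number of points in the patch, and $P$ their Yukawa pair energy. As $N\to\infty$,
$$\mathbb Ek=b^2+o(1),\qquad\mathbb EP\le(b^2+o(1))\,P_R/N.$$

Project these points to the plane, and dilate by $1+o(1)$ so that no distance is smaller than on the sphere. Repeat the result periodically with period $B=b+\sqrt b$. The interaction between different copies is at most $C_Rk^2e^{-\sqrt b/(2R)}$ per cell. Dividing the square into unit squares shows that $k^2\le C_Rb^2(P+k)$. So (6.1) gives
$$B^2\Psi_R(k/B^2)\le P+\delta_b(P+k),\qquad\text{where }\delta_b\to0\text{ as }b\to\infty.$$
Take expectations and use Jensen's inequality. Letting $N\to\infty$ and then $b\to\infty$ gives $\liminf P_R/N\ge\Psi_R(1)$. By (6.3) and (6.2), $c_W\ge\zeta_\triangle(1)/(8\pi)$. $\square$

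## References

1. R. El Hajj, N. Ben Abdallah, *High density limit of the stationary one dimensional Schrödinger–Poisson system*, arXiv:1005.2889.
2. N. Ben Abdallah, F. Méhats, O. Pinaud, *Adiabatic approximation of the Schrödinger–Poisson system with a partial confinement*, SIAM J. Math. Anal. 36 (2005).
3. D. Gontier, S. Lahbabi, A. Maichine, *Density functional theory for two-dimensional homogeneous materials*, arXiv:2102.12987.
4. É. Cancès, D. Gontier, S. Perrin-Roussel, *Kohn–Sham models for encapsulated two-dimensional materials*, arXiv:2606.11785.
5. E. H. Lieb, H. Narnhofer, *The thermodynamic limit for jellium*, J. Stat. Phys. 12 (1975).
6. M. Lewin, E. H. Lieb, R. Seiringer, *The local density approximation in density functional theory*, arXiv:1903.04046.
7. M. A. Csirik, *Equality of the jellium and the uniform electron gas energies*, arXiv:2610.20910.
8. A. B. J. Kuijlaars, E. B. Saff, *Asymptotics for minimal discrete energy on the sphere*, Trans. Amer. Math. Soc. 350 (1998).
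9. J. S. Brauchart, D. P. Hardin, E. B. Saff, *The next-order term for optimal Riesz and logarithmic energy asymptotics on the sphere*, Contemp. Math. 578 (2012).
10. M. Petrache, S. Serfaty, *Next order asymptotics and renormalized energy for Riesz interactions*, J. Inst. Math. Jussieu 16 (2017).
11. L. Bétermin, E. Sandier, *Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere*, Constr. Approx. 47 (2018).
12. OpenAI, *Universal optimality of the triangular lattice*, preprint, 23 September 2026, github.com/openai/math.
13. C. B. Muratov, T. M. Simon, *Wigner crystallization in the plane*, arXiv:2612.00414.
14. T. Ando, A. B. Fowler, F. Stern, *Electronic properties of two-dimensional systems*, Rev. Mod. Phys. 54 (1982).
15. J. G. Conlon, E. H. Lieb, H.-T. Yau, *The $N^{7/5}$ law for charged bosons*, Comm. Math. Phys. 116 (1988).
16. G. M. Graf, D. Schenker, *On the molecular limit of Coulomb gases*, Comm. Math. Phys. 174 (1995).
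17. C. Hainzl, M. Lewin, J. P. Solovej, *The thermodynamic limit of quantum Coulomb systems. Part II*, arXiv:0806.1709.
18. E. H. Lieb, R. Seiringer, *The Stability of Matter in Quantum Mechanics*, Cambridge University Press, 2010.
19. R. L. Frank, A. Laptev, T. Weidl, *Schrödinger Operators: Eigenvalues and Lieb–Thirring Inequalities*, Cambridge University Press, 2023.
20. V. Bach, E. H. Lieb, J. P. Solovej, *Generalized Hartree–Fock theory and the Hubbard model*, J. Stat. Phys. 76 (1994).
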